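\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{On the logarithm in the spread lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fractional Kahn--Kalai theorem, or ``spread lemma,'' produces disjoint members of spread families of $k$-sets by splitting the ground set at random. This works only for spread parameter $O(1/\log k)$. We show that disjointness persists past this point once we pass to a link. Every family of at least $(\log k/(\log\log k)^{1/20})^k$ sets of size $k$ has a link carrying a spread measure that can be coupled with \emph{every} $(10^{-5}\log\log\log k/\log k)$-spread measure on sets of size at most $k^2$ so that the two sets are disjoint with probability at least $1/2$. In neither parameter can the gain over $\log k$ exceed $O(\log\log k)$. One consequence is a sunflower bound $(o(\log k))^k$, which is known to be false for robust sunflowers. The proof runs the argument of Park and Pham against a product measure tilted by a high moment of the family.
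\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

All sets in this paper are subsets of a finite set $X$, and $\mu_p$ is the law of the random set containing each element of $X$ independently with probability $p$. A random set $x$ (or its law) is \emph{$w$-spread} if
\[
\pr(S\sub x)\le w^{|S|}\qquad\forall S\sub X,
\]
and a family is $w$-spread if it supports such a law. The \emph{link} of a family $\F$ at $P$ is $\F_P=\{y\sm P: P\sub y\in\F\}$.

Our starting point is the fractional form, proposed by Talagrand \cite{Tal}, of the conjecture of Kahn and Kalai \cite{KK}. It was proved by Frankston, Kahn, Narayanan and Park, building on work of Alweiss, Lovett, Wu and Zhang \cite{ALWZ}. The original conjecture was then proved by Park and Pham \cite{PP}.

\begin{thm}[\cite{FKNP}]\label{FKNP}
There is a fixed $C$ such that if $\F$ is a $w$-spread family of sets of size at most $k$, where $k\ge2$, and $1\ge p\ge Cw\log k$, then a set with law $\mu_p$ contains a member of $\F$ with probability at least $2/3$.
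\end{thm}

Much subsequent work has aimed to remove all losses other than this $\log k$. For the threshold at which $G_{n,p}$ contains a given graph, Dubroff, Kahn and Park \cite{DKP} showed that the naive first moment bound is correct to within three logarithmic factors. Tran \cite{Tran} reduced this to two, and \cite{OAI} reduced it to one, proving the ``second'' Kahn--Kalai Conjecture. The last logarithm is unavoidable in Theorem~\ref{FKNP}: if $\F$ consists of the sets with one element in each of $k$ disjoint blocks of size $1/w$, then a random set of density $1/2$ is likely to miss a block unless $w=O(1/\log k)$.

Here we ask whether this last logarithm is needed for \emph{disjointness}. In the applications of Theorem~\ref{FKNP} to sunflowers \cite{ALWZ} and to intersection theorems \cite{KZ}, the random set is only a device: one splits $X$ at random and finds a member in each part. In particular, as noted in \cite{ALWZ}, an intersecting family of $k$-sets cannot be $(c/\log k)$-spread. The best known examples, due to Lovett, Solomon and Zhang \cite{LSZ}, are only $O(\log\log k/\log k)$-spread, and we expect that they give the truth.

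\begin{conj}\label{conj}
There is a fixed $c>0$ such that, for large $k$, if $\F$ and $\F'$ are $(c\log\log k/\log k)$-spread families of sets of size at most $k$, then some member of $\F$ is disjoint from some member of $\F'$.
\end{conj}

The block example shows that a uniformly random splitting cannot give any improvement on the order $1/\log k$. Our main result is such an improvement, at the price of replacing one of the two families by a link. The link does not depend on the other family.

\begin{thm}\label{MT}
Let $k$ be sufficiently large and let $\F$ be a family of at least $A^k$ sets of size $k$, where
\[
\frac{\log k}{(\log\log k)^{1/20}}\le A\le\log k .
\]
Then there are a set $P$ with $|P|<k$ and an $(1100/A)$-spread probability measure $\nu$ on $\F_P$ with the following property. For
\[
w=10^{-5}\,\frac{\log\log\log k}{\log k},
\]
every $w$-spread probability measure on sets of size at most $k^2$ can be coupled with $\nu$ so that the two sets are disjoint with probability at least $1/2$.
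\end{thm}

\noindent
Both parameters are within a factor $O(\log\log k)$ of best possible. The conclusion fails for $A=c\log k/\log\log k$, and it fails for $w=\log\log k/\log k$ even when $A=\log k$ (see the end of Section~\ref{sec.prelim}).

\medskip

Recall that an \emph{$r$-sunflower} consists of $r$ sets whose pairwise intersections are all equal. Erd\H{o}s and Rado \cite{ER} conjectured that $C_r^k$ sets of size $k$ must include one, and Theorem~\ref{FKNP} leads to the bound $(Cr\log k)^k$ \cite{ALWZ,Rao,BCW}. That argument produces a ``robust'' sunflower, meaning a link that is likely to have a member inside a random set, and there are families of $((\log k)/8)^{k-\sqrt k}$ sets with no robust sunflower \cite{ALWZ}. Iterating the proof of Theorem~\ref{MT} gets below this barrier. We write $\log^{(j)}$ for the $j$-fold iterated logarithm.

\begin{thm}\label{SUN}
There is a fixed $C$ such that for $r\ge3$ and $k\ge k_0(r)$, any family of at least
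$(C\log k/\log^{(r+1)}k)^k$ sets of size $k$ contains an $r$-sunflower.
\end{thm}

\noindent
\emph{Remarks.} (a) It is reported in \cite{SF} that a very recent preprint of OpenAI proves the Erd\H{o}s--Rado conjecture, using the asymptotic spectrum of tensors. We have not seen that proof, and we do not use it. It would supersede Theorem~\ref{SUN}, which we include to show what spread arguments can do. It would not supersede Theorem~\ref{MT}, which concerns a second, arbitrary family and is false for bounded $A$.

(b) We do not prove Conjecture~\ref{conj}. Two things are missing: our gain is $\log\log\log k$ rather than $\log\log k$, and we do not know how to dispense with $P$.

\medskip

Section~\ref{sec.prelim} sets up the main notions and outlines the argument. Theorems~\ref{MT} and~\ref{SUN} are derived in Section~\ref{sec.MT} from three lemmas, which are proved in Sections~\ref{sec.frag}, \ref{sec.stub} and~\ref{sec.ret}. Nothing is assumed beyond Harris' Inequality and the max-flow min-cut theorem.

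\subsection*{Usage}
Logarithms are natural, and $L=\log k$. We always assume that $k$ is large enough to support our estimates; how large never depends on $X$ or on the families involved. For a family $\G$ we set $\G[Z]=\{y\in\G:y\sub Z\}$, and $\G[Z]_K$ means $(\G[Z])_K$. For a random set $Z$, we use $Z^\rho$ for the union of $Z$ and an independent set with law $\mu_\rho$. The total mass of a measure $\alpha$ is $|\alpha|$, and we also apply ``$w$-spread'' to measures with $|\alpha|\le1$. We often use the fact that conditioning a $w$-spread measure on an event of mass $\gamma$ gives a $(w/\gamma)$-spread measure. Constants are not optimized.

\section{Proof preview and preliminaries}\label{sec.prelim}

Given $A$ as in Theorem~\ref{MT}, we fix
\begin{equation}\label{par1}
\delta=(\log L)^{-1/20},\qquad \sigma=\delta A/4,\qquad q=\lceil 2L^{0.9}\rceil,\qquad \theta=\exp(-2L^{0.9}),
\end{equation}
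and
\begin{equation}\label{par2}
R=L/\sigma,\qquad \eps=1/(8R),\qquad \Lambda=320/\eps,\qquad \eta=\Lambda/\sigma .
\end{equation}
Note that $1\le R\le4(\log L)^{1/10}$. Little is lost by thinking of $\delta,R,\eps,\Lambda$ as constants.

\subsection*{Tilted measures and leading families}

A \emph{weight function} is a function $\Phi:2^X\to[0,\infty)$, not identically zero, that is a maximum of finitely many nonnegative linear combinations of the indicators $Z\mapsto\one[S\sub Z]$ with $|S|\le k^3$. The \emph{$\Phi$-tilt} of $\mu_d$ is the probability measure proportional to $\mu_d(Z)\Phi(Z)$. Set
\[
\widetilde\Phi(Z)=\max\{k^{-4|D|}\,\Phi(Z\cup D): D\sub X\sm Z\},
\]
and call $T\sub Z$ \emph{$b$-removable} (from $Z$) if
\[
\widetilde\Phi(Z\sm T)\ge e^{-b|T|}\Phi(Z).
\]
Thus deleting $T$ should not reduce $\Phi$ too much, but we may put a few elements of $T$ back at a polynomial price for each. The next lemma, proved in Section~\ref{sec.frag}, adapts the minimal fragment argument of \cite{PP} to tilted measures.

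\begin{lem}\label{lem.frag}
Let $Z$ have the $\Phi$-tilt of $\mu_d$ as its law, where $\Phi$ is a weight function and $1/L\le d<1$. Let $1/L\le\rho\le1/2$ and $w,b>0$ satisfy
\[
\xi:=\frac{6wL}{\log(1/\rho)}\left(1+\frac{e^bd}{(1-d)\rho}\right)\le\frac18 .
\]
For any family $\A$ of sets of size at most $k^2$ there is a random family $\U$, defined jointly with $Z$ and $Z^\rho$, such that:

\smallskip\noindent
{\rm(a)} if every member of $\A$ meets $Z^\rho$, then every member of $\A$ contains a member of $\U$;

\smallskip\noindent
{\rm(b)} $\EE\sum\{w^{|T|}: T\in\U,\ T\cap Z\text{ is $b$-removable}\}\le16\xi$.
\end{lem}

For a family $\HH$ of sets of a common size at most $k$, put
\[
\Psi(\HH)=\sum_{y,y'\in\HH}\eta^{-|y\cap y'|}.
\]
If $\HH\neq\emptyset$, its \emph{random pair} is $(y,y')\in\HH^2$ chosen with probability proportional to $\eta^{-|y\cap y'|}$, and we then write $u=y\cup y'$.

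\begin{mydef}
Such a family $\HH$ is \emph{leading} if it is nonempty and $\Psi(\HH_S)\le\sigma^{-2|S|}\Psi(\HH)$ for all $S$.
\end{mydef}

\noindent
(The name is borrowed from the leading extensions of \cite{DKP}, which also come from a maximal choice. Passing to a link that maximizes normalized \emph{size} is the usual first step in this area \cite{ALWZ,KZ}. We will maximize other quantities.)

\begin{prop}\label{prop.lead}
If $(y,y')$ is the random pair of a leading family, then $y\cap y'$ is $1/(\Lambda\sigma)$-spread and $y$ is $(2/\sigma)$-spread.
\end{prop}

\begin{proof}
First, $\pr(S\sub y\cap y')=\eta^{-|S|}\Psi(\HH_S)/\Psi(\HH)\le(\eta\sigma^2)^{-|S|}$. For the second assertion, the kernel
\[
\eta^{-|z\cap z'|}=\sum_{B}(1/\eta-1)^{|B|}\,\one[B\sub z]\,\one[B\sub z']
\]
is positive semidefinite. Splitting according to $B=y'\cap S$ and using Cauchy--Schwarz, we get
\[
\Psi(\HH)\,\pr(S\sub y)\le\sum_{B\sub S}\eta^{-|B|}\sum_{z\in\HH_S,\,z'\in\HH_B}\eta^{-|z\cap z'|}
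\le\sum_{B\sub S}\eta^{-|B|}\sqrt{\Psi(\HH_S)\Psi(\HH_B)} .
\]
The last sum is at most $\sigma^{-|S|}(1+1/\Lambda)^{|S|}\Psi(\HH)$.
\end{proof}

\subsection*{Sketch}

Suppose $w=M/L$ for a large constant $M$. A $w$-spread family $\A$ need not have a member inside a random half of $X$, but it is likely to have one avoiding a random set of density $e^{-CM}$. Such a sparse set is unlikely to contain a member of our link $\G$. So we force it to contain one, by tilting $\mu_\delta$ with a weight function that vanishes unless $\G[Z]\ne\emptyset$. We then have to show that $\A$ can still avoid the tilted set $Z$.

By Lemma~\ref{lem.frag}, it is enough that, for a typical $Z$, there is a spread measure on those $x\in\A$ for which all subsets of $x\cap Z$ are removable. There are two obstacles.

First, some single elements of $Z$ are not removable. In the block example this happens when $Z$ has just one element in a block. We collect such elements in a \emph{kernel} $K(Z)$, and choose $\G$ so that the kernel is $\theta$-spread, which is far better than $w$-spread. Lemma~\ref{lem.ret} says that $\A$ remains spread when we discard its members meeting such a set.

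Second, a large subset of $Z\sm K(Z)$ may fail to be removable; in the block example, the intersection of $Z$ with a block is such a set. Lemma~\ref{lem.stub} says that a spread set is unlikely to contain one. In the example the reason is that there are only $k$ blocks, while a given set of about $\sigma$ elements lies in $x$ with probability at most $w^\sigma\ll1/k$. The factor $\log(1/w)$ in this last comparison is the source of our gain.

\subsection*{Small points}

We will use the standard fact that a $t$-set has at most $(e/\gamma)^{\gamma t}$ subsets of size at most $\gamma t$, for $0<\gamma\le1$.

\begin{prop}\label{prop.small}
{\rm(a)} Let $s\ge16$ and let $u$ be a random set with $\pr(a\in u)\le4/s$ for all $a\in X$. Then each $t$-set $T$ has a subset $D$ with $|D|\le8t/s$ and $\pr(u\cap T\sub D)\ge s^{-8t/s}$.

\smallskip\noindent
{\rm(b)} Let $\alpha,\beta$ be measures on $2^X$ with $|\alpha|\le|\beta|=1$. Suppose that whenever each member of $\A$ meets each member of $\B$, we have $\alpha(\A)\le\gamma$ or $\beta(\B)\le\gamma$. Then there is a measure on pairs of disjoint sets with marginals at most $\alpha$ and $\beta$ and mass at least $|\alpha|-\gamma$.

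\smallskip\noindent
{\rm(c)} Let $x_1,x_2,K$ be jointly distributed sets, with $K$ being $2\theta$-spread. Suppose $w_1,w_2\ge1/L$ and $\pr(S_1\sub x_1,\,S_2\sub x_2)\le w_1^{|S_1|}w_2^{|S_2|}$ for all $S_1,S_2$. Then $x_1\cup x_2\cup K$ is $4(w_1+w_2)$-spread.
\end{prop}

\begin{proof}
(a) If $t\le s/8$, take $D=\emptyset$ and use $1-4t/s\ge e^{-8t/s}$. Otherwise $|u\cap T|\le8t/s$ with probability at least $1/2\ge2^{-8t/s}$, and there are at most $(es/8)^{8t/s}$ possible values of $u\cap T$ of this size.

(b) By the max-flow min-cut theorem, the largest possible mass is the minimum of $|\alpha|-\alpha(\A)+1-\beta(\B)$ over pairs $\A,\B$ as in the statement.

(c) With $\gamma=1/\log L$,
\[
\pr(S_1\sub x_1,\,S_2\sub x_2,\,S_3\sub K)\le\big(w_1^{|S_1|}w_2^{|S_2|}\big)^{1-\gamma}(2\theta)^{\gamma|S_3|}\le(ew_1)^{|S_1|}(ew_2)^{|S_2|}L^{-|S_3|}.
\]
Now sum over the partitions $(S_1,S_2,S_3)$ of a given $S$.
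\end{proof}

\subsection*{Examples}

We check the two claims made after Theorem~\ref{MT}, ignoring rounding. The constructions are variants of those in \cite{ALWZ,LSZ}. Note that if $A>1100$, then a link as in the theorem has at least two members.

Take $k$ disjoint blocks of size $s=L/(2\log L)$. Among the sets with one element in each block, a greedy choice gives a family $\F$ of at least $(s/(2e))^k$ sets, any two of which differ in more than $k/\log s$ blocks. If $|\F_P|\ge2$, then more than $k/\log s$ blocks miss $P$. A uniformly random one of these blocks meets every member of $\F_P$, and it is $(1/L)$-spread because $(\log s)/k\le L^{-s}$.

Next let $t=L/\log L$, and take $k/t$ disjoint blocks, each split into $k$ cells of size $t$. Let $\F$ consist of the $L^k$ unions of one cell from each block. If $|\F_P|\ge2$, then some block misses $P$. Choosing a random element from each cell of this block gives a $(1/t)$-spread $k$-set that meets every member of $\F_P$.

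\section{Proofs of Theorems~\ref{MT} and~\ref{SUN}}\label{sec.MT}

For a link $\G$ of $\F$, define
\[
\Phi_\G(Z)=\max_K\left(\sigma^{2|K|}\,\Psi(\G[Z]_K)\right)^q\qquad\text{and}\qquad N(\G)=\left(\EE_{\mu_\delta}\Phi_\G\right)^{1/(2q)} .
\]
Choose $P$ to maximize $(2\sigma)^{|P|}N(\F_P)$. Since $\Psi(\HH)\ge|\HH|^2$, we have
\[
N(\F)\ge\EE_{\mu_\delta}|\F[Z]|=\delta^k|\F|\ge(4\sigma)^k,
\]
while $N(\{\emptyset\})=1$. So $\F_P\ne\emptyset$ and $|P|<k$.

From now on $\G=\F_P$, $\Phi=\Phi_\G$, and $Z$ has the $\Phi$-tilt of $\mu_\delta$ as its law. Here $\Phi$ is a weight function, since it only involves indicators of sets of size at most $2qk$. For each $Z$ with $\Phi(Z)>0$, fix a maximizing $K=K(Z)$, and set $\HH(Z)=\G[Z]_{K}$. By maximality, $\HH(Z)$ is leading.

If $S\sub K(Z)$, then $\G[Z]_K=\G_S[Z]_{K\sm S}$, so $\Phi(Z)\le\sigma^{2q|S|}\Phi_{\G_S}(Z)$. The choice of $P$ gives $N(\G_S)\le(2\sigma)^{-|S|}N(\G)$, and therefore
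\begin{equation}\label{Kspread}
\pr(S\sub K(Z))\le\sigma^{2q|S|}\big(N(\G_S)/N(\G)\big)^{2q}\le4^{-q|S|}\le\theta^{|S|}.
\end{equation}

Given $Z$, let $y$ be the first member of the random pair of $\HH(Z)$. Then $y\cup K(Z)$ is a member of $\G$ contained in $Z$, and we let $\nu$ be its law. Both theorems follow from the next two propositions, in which
\[
10\delta\le\rho\le1/2,
\]
and $y$ and $Z^\rho$ are conditionally independent given $Z$.

\begin{prop}\label{prop.avoid}
Let $w=\log(1/\rho)/(4000L)$, and let $\alpha$ be a $w$-spread probability measure on sets of size at most $k^2$. Then there is a measure of mass at least $1/2$ on pairs of disjoint sets whose marginals are at most $\alpha$ and the law of $Z^\rho$.
\end{prop}

\begin{prop}\label{prop.cond}
Conditioned on any value of $Z^\rho$, the set $y$ is $128/(\rho A)$-spread.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{MT}]
Proposition~\ref{prop.cond} with $\rho=1/2$ shows that $y$ is $(256/A)$-spread. So $\nu$ is $(1100/A)$-spread, by \eqref{Kspread} and Proposition~\ref{prop.small}(c) with $x_1=\emptyset$ and $w_1=1/L$. Now apply Proposition~\ref{prop.avoid} with $\rho=10\delta$, for which $\log(1/\rho)\ge(\log\log L)/25$. Extend the resulting measure to a coupling of $\alpha$ with $Z^\rho$, and then sample $(Z,y)$ from its conditional law given $Z^\rho$. Since $y\cup K(Z)\sub Z^\rho$, this is the required coupling.
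\end{proof}

\begin{proof}[Proof of Theorem~\ref{SUN}]
Take $A=L/M$ with $M=(\log^{(r+1)}k)/C$; for large $k$ this is in the range of Theorem~\ref{MT}. Define
\[
c_0=1,\qquad \rho_j=\exp(-4000c_j),\qquad c_{j+1}=8c_j+512M/\rho_j .
\]
Put $z_j=10^6c_j$. For a suitable absolute $C$ we have $z_1\le\log^{(r+1)}k$. For $j\ge1$ we have $c_j\ge512M$, so $z_{j+1}\le9z_j\exp(z_j/250)\le\exp(z_j)$. Hence $z_{r-1}\le\log\log L$, and $\rho_j\ge(\log L)^{-1/250}\ge10\delta$ for all $j<r$.

We show by induction on $j\le r$ that there is a $(c_j/L)$-spread probability measure $\alpha_j$ on unions of $j$ pairwise disjoint members of $\G$. Let $\alpha_0$ be the point mass at $\emptyset$. Given $\alpha_j$, apply Proposition~\ref{prop.avoid} with $\rho=\rho_j$ and normalize, obtaining a random pair $(x,Z^\rho)$ of disjoint sets. Then sample $(Z,y)$ from its original conditional law given $Z^\rho$, independently of $x$.

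In the resulting distribution, $x$ is $(2c_j/L)$-spread and $K(Z)$ is $2\theta$-spread. Also, given $x$, the set $y$ is $128M/(\rho_jL)$-spread, by Proposition~\ref{prop.cond}. So Proposition~\ref{prop.small}(c) allows us to take $\alpha_{j+1}$ to be the law of $x\cup y\cup K(Z)$.

Thus $\G$ has $r$ pairwise disjoint members. They are nonempty, and adding $P$ to each gives an $r$-sunflower in $\F$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.cond}]
Given $Z^\rho=B$, the probability of a set $Z\sub B$ is proportional to $\omega^{|Z|}\Phi(Z)$, where $\omega=\delta/((1-\delta)\rho)\in[\delta,1]$. Fix a $t$-set $S$ and suppose $S\sub Z\sm K(Z)$. By Propositions~\ref{prop.lead} and~\ref{prop.small}(a), applied to the random pair of $\HH(Z)$, there is $D\sub S$ with $|D|\le8t/\sigma$ and
\[
\Phi(Z\sm(S\sm D))\ge\pr(u\cap S\sub D)^q\,\Phi(Z)\ge\sigma^{-8qt/\sigma}\Phi(Z)\ge2^{-t}\Phi(Z).
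\]
(For the first inequality, use $K(Z)$ in the maximum defining the left side.) For a given $D$, the map $Z\mapsto Z\sm(S\sm D)$ is injective on sets containing $S$. Summing over $D$ gives
\[
\pr(S\sub Z\sm K(Z)\mid Z^\rho=B)\le4^t\omega^{t-8t/\sigma}\le(8\omega)^t\le(16\delta/\rho)^t .
\]
Given $Z$, the set $y$ is a $(2/\sigma)$-spread subset of $Z\sm K(Z)$, and $(2/\sigma)(16\delta/\rho)=128/(\rho A)$.
\end{proof}

For Proposition~\ref{prop.avoid} we need the two lemmas promised in the sketch. Call a $t$-set $T$ \emph{stubborn} for a leading family if its random pair satisfies
\[
\pr(|u\cap T|\le\eps t/\sigma)<\exp(-3\Lambda t/\sigma).
\]

\begin{lem}\label{lem.stub}
For any leading family, an $L^{-1/2}$-spread random set contains a stubborn set with probability at most $1/2$.
\end{lem}

\begin{lem}\label{lem.ret}
Let $\A$ be a $w$-spread family of sets of size at most $k^2$, where $L^{-2}\le w\le L^{-0.95}$, and let $K$ be a $\theta$-spread random set of size at most $k$. Then with probability at least $0.9$, the family $\{x\in\A:x\cap K=\emptyset\}$ is $2w$-spread.
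\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop.avoid}]
We first observe that
\begin{equation}\label{rem}
\text{if $T\sub Z\sm K(Z)$ is not stubborn for $\HH(Z)$, then $T$ is $1$-removable.}
\end{equation}
Indeed, with $t=|T|$, some $D\sub T$ of size at most $\eps t/\sigma$ has
\[
\pr(u\cap T=D)\ge\exp(-3\Lambda t/\sigma)\,(e\sigma/\eps)^{-\eps t/\sigma}\ge\exp(-t/(2q)),
\]
by \eqref{par1} and \eqref{par2}. So $\Phi(Z\sm(T\sm D))\ge e^{-t/2}\Phi(Z)$. Since $k^{-4|D|}\ge e^{-4R\eps t}=e^{-t/2}$, this gives \eqref{rem}.

By Proposition~\ref{prop.small}(b), it is enough to show the following: if $\A$ is a part of the support of $\alpha$ with $\alpha(\A)>1/2$, then the event $E$ that all members of $\A$ meet $Z^\rho$ has probability at most $1/2$.

Such an $\A$ is $2w$-spread. By \eqref{Kspread} and Lemma~\ref{lem.ret}, with probability at least $0.9$ there is a $4w$-spread probability measure $\alpha_Z$ on the members of $\A$ that miss $K(Z)$. Apply Lemma~\ref{lem.frag} to $\A$, with $d=\delta$, $b=1$, and $4w$ in place of $w$. Here $\xi\le48/4000$.

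Suppose that $E$ holds and $\alpha_Z$ exists. By Lemma~\ref{lem.stub}, $\alpha_Z$ gives mass at least $1/2$ to the sets $x$ that contain no set stubborn for $\HH(Z)$. Each such $x$ contains some $T\in\U$, and $T\cap Z$ is $1$-removable by \eqref{rem}. Since $\alpha_Z$ is $4w$-spread,
\[
\sum\{(4w)^{|T|}:T\in\U,\ T\cap Z\text{ is $1$-removable}\}\ge1/2 .
\]
Markov's Inequality now gives $\pr(E)\le0.1+32\xi<1/2$.
\end{proof}

\section{Proof of Lemma~\ref{lem.frag}}\label{sec.frag}

We begin by showing that
\begin{equation}\label{smooth}
\EE_{\mu_d}\widetilde\Phi\le2\,\EE_{\mu_d}\Phi .
\end{equation}
If $\Phi(Y)>0$, call $a\in Y$ \emph{essential} for $Y$ if $\Phi(Y\sm\{a\})\le\Phi(Y)/2$. Let $\varphi$ be one of the linear combinations defining $\Phi$, with $\varphi(Y)=\Phi(Y)$. Then
\[
\sum_{a\in Y}\big(\Phi(Y)-\Phi(Y\sm\{a\})\big)\le\sum_{a\in Y}\big(\varphi(Y)-\varphi(Y\sm\{a\})\big)\le k^3\Phi(Y),
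\]
so there are at most $2k^3$ essential elements. If $D$ attains the maximum in $\widetilde\Phi(Z')>0$, then each element of $D$ is essential for $Y=Z'\cup D$, and $\mu_d(Z')\le d^{-|D|}\mu_d(Y)$. So the left side of \eqref{smooth} is at most $(1+k^{-4}/d)^{2k^3}\EE_{\mu_d}\Phi$, which proves \eqref{smooth}.

\medskip

Let $m_j=2^{-j}k^2$, and let $J$ be the first index with $m_J<1$; thus $J\le3L$. Define $p$ by $(1-p)^J=\rho$, noting that $p\ge\log(1/\rho)/(6L)$. Give the elements of $X$ labels $\tau(a)\in\{1,\dots,J,\infty\}$, independent of each other and of $Z$, with $\pr(\tau(a)>j)=(1-p)^j$ for $j\le J$. Set
\[
Z_j=Z\cup\{a:\tau(a)>j\}\qquad\text{and}\qquad\A_j=\{x\in\A:|x\cap Z_j|\le m_j\}.
\]
Then $Z_0=X$, $\A_0=\A$, and we may take $Z^\rho=Z_J$. For $1\le j\le J$, let $\U_j$ consist of those inclusion-minimal members of $\{x\cap Z_j:x\in\A_{j-1}\}$ that have size greater than $m_j$. Let $\U=\bigcup_j\U_j$.

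For (a), suppose $x_0\in\A$ contains no member of $\U$. Given $x_{j-1}\in\A_{j-1}$ with $x_{j-1}\cap Z_{j-1}\sub x_0$, choose $x_j\in\A_{j-1}$ with $x_j\cap Z_j$ minimal subject to being contained in $x_{j-1}\cap Z_j$. This set lies in $x_0$, so it is not in $\U_j$, and hence $x_j\in\A_j$. In the end $x_J\cap Z_J=\emptyset$.

\medskip

For (b), fix $j$ and an integer $m\in(m_j,m_{j-1}]$. Consider the triples $(Z,\tau,T)$ with $T\in\U_j$, $|T|=m$, and $T_1:=T\cap Z$ being $b$-removable. To such a triple associate $Z'=Z\sm T_1$ and the labeling $\tau'$ obtained from $\tau$ by changing all labels on $T$ to $j$. The sets defined from $(Z',\tau')$ are
\[
Z'_{j-1}=Z_{j-1}\qquad\text{and}\qquad Z'_j=Z_j\sm T .
\]
So $(Z',\tau')$ determines $\A_{j-1}$, and some member of $\A_{j-1}$ misses $Z_j'$. Let $\chi$ be the first such member in some fixed order. Then $\chi\cap Z_j\sub T$, and minimality forces equality. Thus $T\sub\chi\cap Z'_{j-1}$, which leaves at most $2^{m_{j-1}}\le4^m$ possibilities for $T$ given $(Z',\tau')$.

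Now fix $Z'$, $\tau'$, $T$ and $T_1$. These determine $Z$, and by removability its probability is at most
\[
\left(\frac{e^bd}{1-d}\right)^{|T_1|}\frac{\mu_d(Z')\widetilde\Phi(Z')}{\EE_{\mu_d}\Phi}.
\]
The labeling $\tau$ agrees with $\tau'$ off $T$ and exceeds $j$ on $T\sm T_1$. The label $j$ has probability $p(1-p)^{j-1}\ge p\rho$, so the total probability of these labelings is at most $\pr(\tau')\,p^{-m}\rho^{-|T_1|}$.

Sum over $T_1$, then over $T$, and then over $(Z',\tau')$, using \eqref{smooth}. This shows that sets of size $m$ in $\U_j$ contribute at most
\[
2\cdot4^m\left(\frac wp\right)^m\left(1+\frac{e^bd}{(1-d)\rho}\right)^m\le2(4\xi)^m
\]
to the expectation in (b). Each $m\ge1$ occurs for at most one $j$, so the total is at most $8\xi/(1-4\xi)\le16\xi$. \qed

\section{Proof of Lemma~\ref{lem.stub}}\label{sec.stub}

Let $\HH$ be leading, with random pair $(y,y')$ and $u=y\cup y'$. If $|T|=t\le\sigma/8$, then Proposition~\ref{prop.lead} gives $\pr(u\cap T=\emptyset)\ge1-4t/\sigma\ge e^{-8t/\sigma}$, so $T$ is not stubborn. We therefore fix $t>\sigma/8$, and set $z=\Lambda t/\sigma>\Lambda/8$.

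The plan is to describe a random procedure, depending only on $\HH$ and $t$, that has a reasonable chance of finding a substantial part of any given stubborn $t$-set. No such procedure can do this for a spread random set.

\medskip

We use a form of the resampling step of Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ}. Let $W\sim\mu_\eta$ be independent of $(y,y')$, and put $U=u\cup W$. Since $|y\cap y'|+|y\cup y'|$ is constant, the probability of a triple $(y,y',U)$ with $y,y'\in\HH[U]$ is proportional to $\mu_\eta(U)$. So given $U$, the sets $y,y'$ are independent and uniform in $\HH[U]$. Let $y_1,y_1'$ be two further independent uniform samples from $\HH[U]$, and put $u_1=y_1\cup y_1'$. Then $u_1$ has the law of $u$, and $y\cap y_1$ has the law of $y\cap y'$. Define
\[
h_W(a)=\frac\sigma2\,\pr(a\in y\cap y_1\mid W),\qquad h_W(T)=\sum_{a\in T}h_W(a).
\]
Since $y$ is independent of $W$,
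\begin{equation}\label{hbd}
h_W(a)\le\frac\sigma2\,\pr(a\in y)\le1 .
\end{equation}
Let $X_0=\{a:\pr(a\in y)\ge\sigma^{-2}\}$, so that $|X_0|\le k\sigma^2\le k^2$.

\begin{claim}\label{cl.step}
Let $T$ be a stubborn $t$-set, and let $f:X\to[0,1]$ have $\sum_af(a)\le\Lambda^3t$. Then with probability at least $e^{-3z}$,
\begin{equation}\label{success}
h_W(T\cap X_0)\ge\eps t/20\qquad\text{and}\qquad\sum_af(a)h_W(a)\le2\Lambda^2t .
\end{equation}
\end{claim}

\begin{proof}
We have $\pr(W\cap T=\emptyset)=(1-\eta)^t\ge e^{-2z}$. Since $T$ is stubborn, the set of $W$ with $\pr(|u_1\cap T|\le\eps t/\sigma\mid W)>1/2$ has probability at most $2e^{-3z}$. Suppose $W$ misses $T$ and is not in this set. Then $u_1\cap T\sub u$, and by symmetry among the four intersections of $y$ or $y'$ with $y_1$ or $y_1'$,
\[
\frac{\eps t}{2\sigma}\le\EE\big(|u_1\cap T|\ \big|\ W\big)\le\frac8\sigma\,h_W(T).
\]
By \eqref{hbd}, $h_W(T\sm X_0)\le t/\sigma$, so the first part of \eqref{success} holds.

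For the second part, Jensen's Inequality and Proposition~\ref{prop.lead} give
\[
\EE\exp\Big(\frac2\sigma\sum_af(a)h_W(a)\Big)\le\EE\prod_{a\in y\cap y_1}e^{f(a)}\le\prod_a\Big(1+\frac{e^{f(a)}-1}{\Lambda\sigma}\Big)\le\exp(2\Lambda^2t/\sigma).
\]
So the second part fails with probability at most $e^{-2\Lambda z}$. Finally, $e^{-2z}-2e^{-3z}-e^{-2\Lambda z}\ge e^{-3z}$.
\end{proof}

The procedure is a multiplicative weights update. Let $I=\lfloor\Lambda L\rfloor+1$, and let $W_1,\dots,W_I$ be independent copies of $W$. Set $f_0=k^{-2}\one_{X_0}$ and
\[
f_i(a)=\min\left\{1,\ f_{i-1}(a)\,\frac{1+h_{W_i}(a)}{1+2/\Lambda}\right\},\qquad Y_i=\{a:f_i(a)\ge1/2\}.
\]
Say a set $x$ is \emph{caught} if, for some $0\le i<I$,
\[
|Y_i|\le2\Lambda^3t\qquad\text{and}\qquad|x\cap Y_i|>\eps t/40 .
\]

\begin{claim}\label{cl.caught}
Each stubborn $t$-set $T$ is caught with probability at least $e^{-3zI}$.
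\end{claim}

\begin{proof}
If $\sum f_{i-1}\le\Lambda^3t$ and \eqref{success} holds for $(f_{i-1},W_i)$, then also $\sum f_i\le\Lambda^3t$. So by Claim~\ref{cl.step}, with probability at least $e^{-3zI}$ we have \eqref{success} at all $I$ steps, and then $|Y_i|\le2\Lambda^3t$ for all $i$.

Suppose this happens but $T$ is not caught. For $a\in X_0$, step $i$ increases $\log f(a)$ by at least $-2/\Lambda$. If $a\notin Y_{i-1}$, there is no truncation, and the increase is at least $h_{W_i}(a)/2-2/\Lambda$. Hence each step increases $\sum_{a\in T\cap X_0}\log f(a)$ by at least
\[
\frac12\Big(\frac{\eps t}{20}-\frac{\eps t}{40}\Big)-\frac{2t}\Lambda=\frac{2t}\Lambda .
\]
This sum starts at no less than $-2Lt$ and is never positive, which contradicts $I>\Lambda L$.
\end{proof}

Now let $x$ be $L^{-1/2}$-spread and independent of the $W_i$. For a fixed $Y$ of size at most $2\Lambda^3t$, a union bound over the subsets of $Y$ of size $\lceil\eps t/40\rceil$ gives
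\[
\pr(|x\cap Y|>\eps t/40)\le\Big(\frac{80e\Lambda^3}{\eps\sqrt L}\Big)^{\eps t/40}\le L^{-\eps t/100}.
\]
So $x$ is caught with probability at most $IL^{-\eps t/100}$. A superset of a caught set is caught, so Claim~\ref{cl.caught} yields
\[
\pr(x\text{ contains a stubborn $t$-set})\le I\,e^{3zI}\,L^{-\eps t/100}.
\]
Here $\log I\le t$ and $3zI=O(R^3t)$, while $(\eps/100)\log L=(\log L)/(800R)$. Since $R^4=o(\log L)$, the bound is at most $e^{-t}$. Summing over $t>\sigma/8$ completes the proof. \qed

\section{Proof of Lemma~\ref{lem.ret}}\label{sec.ret}

Simply conditioning on $x\cap K=\emptyset$ can destroy spread, since this event may be exponentially unlikely. Instead we split the measure into pieces on which a suitable conditioning is harmless. Each piece has a much smaller set of its own that must also avoid $K$, and we handle these sets by induction.

In this section we use
\[
n=\lceil L^{1.15}\rceil,\qquad n'=\frac n{n-1},\qquad s=L^{1/2},\qquad\gamma=L^{-0.2},\qquad J=\lfloor2L^{0.1}\rfloor+1,
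\]
and, for $0\le j\le J$,
\[
m_j=\exp(jL^{0.9}),\qquad\theta_j=\theta\exp(jL^{0.7}).
\]
Thus $k^2<m_J\le k^3/n$, and $n\theta_jm_j<m_{j-1}$ for $j\ge1$. We regard a random set as a function $x$ on a finite probability space $\Omega$, and write $\alpha(g)$ for the integral of a function $g$ against a measure $\alpha$.

\begin{claim}\label{cl.piece}
Let $1\le j\le J$. Suppose the random set $x$ on $(\Omega,\alpha)$ satisfies $|x|<m_j$ and $\alpha(S\sub x)\le w^{|S|}/\gamma$ for all $S$. Then there are a set $P$ with $|P|<m_{j-1}$, a law $\pi$ on sets $Y\sub X$, and probability measures $\nu_Y\ll\alpha$ supported on $\{P\sub x\sub P\cup Y\}$, for which, with $\nu=\EE_\pi\nu_Y$, the following hold.

\smallskip\noindent
(a) $\EE_\pi\,\nu_Y(g)^n\le\nu(g)^{n-1}$ for every $g:\Omega\to[0,1]$.

\smallskip\noindent
(b) $\sum\{\pi(Y)\nu_Y(\omega):Y\cap S=\emptyset\}\le\theta_j^{|S|}\nu(\omega)$ for all $\omega$ and $S$.

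\smallskip\noindent
(c) For every $\theta_{j-1}$-spread measure $\beta$ on sets of size at most $k$, there is a measure on pairs of disjoint sets with marginals at most $\beta$ and $\pi$ and mass at least $|\beta|-\gamma$.
\end{claim}

\begin{proof}
Write $\mu=\mu_{1-\theta_j}$. For a set $P$ and a function $f\ge0$ supported on $\{P\sub x\}$, with $\alpha(f)>0$, put
\[
\Phi_{P,f}(Y)=\alpha\big(f\cdot\one[x\sm P\sub Y]\big)^n,\qquad V(P,f)=\frac{s^{|P|}\,\EE_\mu\Phi_{P,f}}{\alpha(f^{n'})^{n-1}} .
\]
This is invariant under scaling of $f$, so by compactness we may choose $(P,f)$ maximizing $V$, with $\alpha(f^{n'})=1$. Then $\Phi=\Phi_{P,f}$ is a weight function. Let $\pi$ be the $\Phi$-tilt of $\mu$, and let $\nu_Y$ be proportional to $f\cdot\one[x\sm P\sub Y]\,\alpha$.

By H\"older's Inequality, $\Phi\le\alpha(P\sub x)$. By Jensen's Inequality, $V(\emptyset,1)\ge(1-\theta_j)^{nm_j}$. So if $P\ne\emptyset$, then
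\[
\exp(-2n\theta_jm_j)\le V(P,f)\le(sw)^{|P|}/\gamma\le L^{-|P|/4},
\]
which gives $|P|\le n\theta_jm_j<m_{j-1}$.

For any $g\ge0$, comparing $V(P,fg)$ with $V(P,f)$ gives
\[
\EE_\pi\,\nu_Y(g)^n\le\alpha(f^{n'}g^{n'})^{n-1},
\]
with equality at $g=1$. Differentiating there shows that $\nu=f^{n'}\alpha$, and (a) follows.

For fixed $\omega$, the quantity $\pi(Y)\nu_Y(\omega)$ is $\mu(Y)$ times an increasing function of $Y$. So (b) follows from Harris' Inequality.

For (c), let $a\notin P$ have $v_a:=\nu(a\in x)>0$, and put $g=\one[a\in x]$. Then
\[
1\ge\frac{V(P\cup\{a\},fg)}{V(P,f)}\ge\frac{s\,\EE_\pi\,\nu_Y(g)^n}{v_a^{\,n-1}}\ge s\,v_a .
\]
Call $Y$ \emph{good} if $\nu_Y(a\in x)\le4/s$ for all $a\notin P$. By (a) and the bound $v_a\le1/s$,
\[
\pi(Y\text{ is not good})\le\sum_{a\notin P}v_a^{\,n-1}(s/4)^n\le m_js^24^{-n}\le\gamma/2 .
\]
Suppose $Y$ is good and $T\sub Y$ has size $t$. Proposition~\ref{prop.small}(a), applied to $x\sm P$ under $\nu_Y$, gives
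\[
\widetilde\Phi(Y\sm T)\ge k^{-32t/s}s^{-8nt/s}\,\Phi(Y).
\]
So all subsets of a good $Y$ are $b$-removable, with $b=L^{0.66}$.

Now let $\A$ be a part of the support of $\beta$ with $\beta(\A)>\gamma$, so that $\A$ is $(\theta_{j-1}/\gamma)$-spread. Apply Lemma~\ref{lem.frag} with $d=1-\theta_j$, $\rho=1/2$, and $\theta_{j-1}/\gamma$ in place of $w$. Since $\theta_{j-1}/\theta_j=\exp(-L^{0.7})$, we have $16\xi\le\gamma/2$. If $Y$ is good and meets every member of $\A$, then the sum in Lemma~\ref{lem.frag}(b) is at least $1$. So $Y$ meets every member of $\A$ with probability at most $\gamma$, and (c) follows from Proposition~\ref{prop.small}(b).
\end{proof}

Let $\kappa$ be the law of $K$. For a measure $Q$ on pairs $(\omega,K)$ and a function $g$ on $\Omega$, write
\[
Qg(K)=\sum_\omega Q(\omega,K)g(\omega)/\kappa(K).
\]

\begin{claim}\label{cl.couple}
Let $0\le j\le J$, and let $x$ be a $w$-spread random set on $(\Omega,\alpha)$ with $|x|<m_j$. Then there is a measure $Q$ on the pairs $(\omega,K)$ with $x(\omega)\cap K=\emptyset$ such that:

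\smallskip\noindent
(i) the second marginal of $Q$ is at most $\kappa$, and $|Q|\ge1-2j\gamma$;

\smallskip\noindent
(ii) $\sum_{K\supseteq S}Q(\omega,K)\le\theta_j^{|S|}\alpha(\omega)$ for all $\omega$ and $S$;

\smallskip\noindent
(iii) for each $g:\Omega\to[0,1]$ there are functions $\zeta_1,\dots,\zeta_j\ge0$ of $K$, with $\EE\zeta_l^n\le1$ for each $l$, such that
\[
Qg\le\alpha(g)^{(1-1/n)^j}\,\zeta_1\cdots\zeta_j .
\]
\end{claim}

\begin{proof}
If $j=0$, then $x=\emptyset$ and we take $Q=\alpha\times\kappa$. So let $j\ge1$.

Apply Claim~\ref{cl.piece} to $\alpha$, and subtract from $\alpha$ the largest multiple of the resulting $\nu$ that leaves a nonnegative measure. Repeat with the normalized remainder for as long as the remainder has mass greater than $\gamma$. The support shrinks at each step, so we obtain finitely many systems $(P_i,\pi_i,\nu_{i,Y},\nu_i)$ and numbers $c_i>0$ with
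\[
\sum_ic_i\nu_i\le\alpha\qquad\text{and}\qquad\sum_ic_i\ge1-\gamma .
\]

Let $\Omega'$ consist of the indices $i$, with masses $c_i$, and one more point $*$ carrying the remaining mass. Set $P_*=\emptyset$. Since $\nu_i$ is supported on $\{P_i\sub x\}$, the random set $i\mapsto P_i$ on $\Omega'$ is $w$-spread. Its size is less than $m_{j-1}$, so induction provides a measure $Q'$ for it.

By (ii) for $Q'$, each measure $Q'(i,\cdot)/c_i$ with $i\neq *$ is $\theta_{j-1}$-spread. Let $\Gamma_i$ be the measure on disjoint pairs $(K,Y)$ given for it by Claim~\ref{cl.piece}(c), and define
\[
Q(\omega,K)=\sum_{i\ne*}\sum_Yc_i\,\Gamma_i(K,Y)\,\nu_{i,Y}(\omega).
\]
In any nonzero term, $x(\omega)\sub P_i\cup Y$, and $K$ misses both $P_i$ and $Y$. In passing from $Q'$ to $Q$ we lose mass at most $\gamma$ at $*$ and at most $\gamma$ in the $\Gamma_i$, so (i) holds. If $S\sub K$, then $Y\cap S=\emptyset$, so (ii) follows from Claim~\ref{cl.piece}(b) and $\sum c_i\nu_i\le\alpha$.

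For (iii), let $g'(i)=\nu_i(g)$ and $g'(*)=0$. The mean of $g'$ is at most $\alpha(g)$. By Claim~\ref{cl.piece}(a) we may write $\nu_{i,Y}(g)=g'(i)^{1-1/n}\psi_i(Y)$ with $\EE_{\pi_i}\psi_i^n\le1$. H\"older's Inequality then gives
\[
Qg\le(Q'g')^{1-1/n}\,\zeta_j,\qquad\text{where}\quad\zeta_j(K)^n=\sum_{i\ne*}\sum_Yc_i\,\Gamma_i(K,Y)\,\psi_i(Y)^n/\kappa(K).
\]
Here $\EE\zeta_j^n\le\sum c_i\le1$. Now apply (iii) for $Q'$, noting that the condition $\EE\zeta^n\le1$ is preserved when $\zeta$ is replaced by $\zeta^{1-1/n}$.
\end{proof}

To finish the proof of Lemma~\ref{lem.ret}, apply Claim~\ref{cl.couple} with $j=J$ to a $w$-spread probability measure $\alpha$ on $\Omega=\A$. For nonempty $S$, let $g_S=\one[S\sub x]$ and $\alpha_S=\alpha(g_S)$. If $\alpha_S=0$, then $Qg_S=0$. Otherwise, by Markov's Inequality, the functions $\zeta_l$ belonging to $g_S$ all satisfy $\zeta_l^n\le k^{3|S|}/\alpha_S$, except with probability at most $J\alpha_Sk^{-3|S|}$. These exceptional probabilities sum to at most
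\[
J\big((1+k^{-3})^{k^2}-1\big)=o(1).
\]
So with probability $1-o(1)$, for every nonempty $S$,
\[
Qg_S(K)\le\alpha_S^{\,1-2J/n}\,k^{3J|S|/n}\le(1.1w)^{|S|},
\]
where we used $JL/n=o(1)$ and $w\ge L^{-2}$. By (i), $Q1(K)\le1$ has mean at least $1-2J\gamma=1-o(1)$, so $Q1(K)\ge0.6$ with probability $1-o(1)$. When both events hold, normalizing $Q(\cdot,K)$ gives a $2w$-spread probability measure on the members of $\A$ that miss $K$. \qed

\end{document}
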